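\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HsSet}{\mathcal{H}}
\newcommand{\ch}[1]{\textup{\textsc{ch}}(#1)}
\newcommand{\fh}[1]{\textup{\textsc{fh}}(#1)}
\newcommand{\Search}{\textup{\textsc{Search}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\poly}{poly}

\title{Finding All Vertices of a Polytope in $2^{N^{o(1)}}$ Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{vertex enumeration} in variable dimension, with no
assumption of general position.

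Suppose that $m$ halfspaces define a polytope with $n$ vertices, and let
$N=m+n$. Finding the vertices efficiently in terms of $N$ is a classic open
problem, and the known worst-case bounds are exponential in a power of $N$.

We give a deterministic algorithm that prints only vertices and that has
printed all of them after $\exp\big(2^{O(\log^{2/3}N)}\big)=2^{N^{o(1)}}$
steps, up to a factor polynomial in the bit length of the input. More
precisely, if every vertex lies on at most $\Delta$ edges, the cost per vertex
is $\exp(m^{o(1)}\log^5\Delta)$. By polarity, the same holds for the facets of
a convex hull. In order to stop, the algorithm needs an upper bound on
$\Delta$ or on $n$, which may be very crude. It does not certify by itself
that its list is complete.
\end{abstract}

\section{Introduction}

A polytope in $\R^d$ can be given as the convex hull $\ch{P}$ of a finite
point set $P$, or as the intersection $\fh{\HsSet}$ of a finite set $\HsSet$
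of halfspaces. Barba and Mulzer~\cite{BM} studied how to compare two polytopes
when one is given in each form, and they tested for intersection in time
$d^{O(d)}(|P|+|\HsSet|)$. Their problem is a linear program with $|P|$
variables, so it now has a strongly polynomial algorithm even if $d$ is part
of the input~\cite{OpenAI,LTF}. Among the other comparisons, the inclusion
$\ch{P}\subseteq\fh{\HsSet}$ is trivial to check, and the reverse inclusion is
coNP-complete~\cite{FO}. What remains is to decide whether
$\ch{P}=\fh{\HsSet}$. This is \emph{polytope verification}, an open problem
that is attributed to Lov\'asz~\cite{Fukuda}.

The interest in this question comes from the task of converting one
description into the other~\cite{ABS,KP}. In \emph{vertex enumeration}, we are
given $m$ rational inequalities of total bit length $L$ that define a polytope
$Q$, and we want its $n$ vertices. The polar task is to compute the facets of
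a convex hull. Since $n$ can be exponential in $m$, the running time is
measured in terms of $N=m+n$. Polynomial bounds are known for several classes
of polytopes. For general polytopes, the methods that we review in
Section~\ref{sec:existing} only have bounds exponential in a power of $N$.
This does not change if $n$ is known in advance.

We show that exponential time is not needed to find the vertices. Let
$\Delta\ge 2$ be an upper bound on the number of edges at a vertex of $Q$. Our
main result, Theorem~\ref{thm:main}, is a deterministic algorithm that is
given $\Delta$ and lists all vertices of $Q$ in time
\[
  n\cdot\exp\Big(2^{O(\log^{2/3}m)}\log^5\Delta\Big)\cdot\poly(L).
\]
The choice $\Delta=N$ is always valid, and it gives
$2^{N^{o(1)}}\poly(L)$. Any bound $\Delta\le 2^{N^{o(1)}}$ does equally well.
The dimension and the degeneracy are arbitrary, and the theorem also covers
unbounded polyhedra.

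The result has one important limitation. If no bound $\Delta$ is supplied,
the algorithm still prints every vertex within $2^{N^{o(1)}}\poly(L)$ steps,
but it cannot tell that it is finished. Thus, we do not settle polytope
verification in general. We solve it in time $2^{N^{o(1)}}\poly(L)$, with
$N=|P|+|\HsSet|$, under the promise that at most $2^{N^{o(1)}}$ vertices are
missing from $P$. This already excludes hardness proofs in which the missing
vertices correspond to the satisfying assignments of a formula, unless every
problem in NP has a randomized algorithm of this speed
(Corollary~\ref{cor:reduction}).

The algorithm, given in Section~\ref{sec:algorithm}, is a branching procedure
on the incidences between the inequalities and the vertices found so far. It
uses the coordinates only in linear programs. In a typical step, it offers a
few faces and quotients of $Q$, each of them noticeably simpler than $Q$. The
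main work is to prove that one of them still shows that a vertex is missing
(Lemma~\ref{lem:key}). For this, we choose in Section~\ref{sec:tools} a
missing point and a separating hyperplane that are extremal for a product of
two geometric means. In Section~\ref{sec:correct}, we cut both into pieces,
and we reassemble the pieces at random to contradict extremality.

\section{How far existing tools go}\label{sec:existing}

If we ignore the size of the output, then $O(m^{\lfloor d/2\rfloor})$ time is
sufficient and necessary for every fixed $d\ge 4$~\cite{Chazelle}. There are
algorithms that are polynomial in the total number of faces~\cite{Swart}, but
a $d$-polytope has at least $2^d$ faces.

\subsubsection*{Pivoting and insertion}

Pivoting takes time polynomial in $N$ and $L$ for simple
polytopes~\cite{AF}, and a primal-dual variant does the same for simplicial
polytopes~\cite{BFM}. A different method handles $0/1$-polytopes~\cite{BL}. On
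degenerate input, pivoting in effect triangulates the polytope or its polar.
The double description method~\cite{MRTT} inserts the inequalities one at a
time instead. Avis, Bremner, and Seidel~\cite{ABS} and Bremner~\cite{Bremner}
proved that neither approach is polynomial in $N$. For an example in their
spirit, let $S$ be the polar of a product of two $t$-simplices. Then
$S\times S$ has $O(t^2)$ vertices and facets. Both $S\times S$ and its polar
have a product of two $(t-1)$-simplices as a face, so their triangulations
have size $2^{\Omega(\sqrt N)}$.

\subsubsection*{Looking for one more vertex}

To enumerate the vertices, it suffices to extend any incomplete list of
them~\cite{ABS}. Joswig and Ziegler~\cite{JZ} detect incompleteness from the
vertex-facet incidences, through the homology of a complex that may be
exponentially large. Recently, Allamigeon, Id-Sahra, and Strub~\cite{AIS} gave
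formally checked certificates for vertex lists. For unbounded polyhedra, it is
NP-hard to decide whether a list of vertices can be extended~\cite{KBBEG}. One
can also walk along the graph of $Q$ and solve one subproblem for each vertex
cone. This is known as \emph{adjacency decomposition}~\cite{BDS}, and we use
it as our outer loop. By itself, it reduces the dimension only by one.

\subsubsection*{Monotone dualization}

The closest relative of our algorithm is the quasi-polynomial test of Fredman
and Khachiyan~\cite{FK} for the duality of two monotone Boolean formulas. They
use a random assignment to show that two short dual formulas have a frequent
variable, and they branch on it. We borrow this plan. However, their random
assignment is a random face of a simplex, and we know of no substitute for it
in a general polytope. Our random construction is metric instead. It plays a
union bound over the vertices against a union bound over the facets, an idea
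that goes back to Figiel, Lindenstrauss, and Milman~\cite{FLM}.

\section{Geometric Preliminaries}\label{sec:tools}

We work with cones. For $X\subseteq\R^d$, let $\cone X$ be the set of
nonnegative combinations of $X$, let $X^\perp$ be the orthogonal complement of
$X$, and let
\[
  X^\circ=\{y\in\R^d\mid \ip{y}{x}\ge 0\text{ for all }x\in X\}.
\]
If $X$ is finite, then $X^\circ$ is finitely generated and
$(X^\circ)^\circ=\cone X$. For these facts, and for polynomial-time linear
programming, see Schrijver~\cite{Schrijver}. We say that $y$ is \emph{positive
on} $x$ if $\ip{y}{x}>0$. Logarithms have base~$2$.

\subsection{Pairs, Witnesses, and Contractions}

A \emph{pair} $(V,H)$ consists of a finite set $V\subset\R^d$ of
\emph{generators} and a finite set $H\subset\R^d$ of \emph{normals}, such that
$\ip{b}{r}\ge 0$ for all $b\in H$ and $r\in V$. Thus,
$\cone V\subseteq H^\circ$ and $\cone H\subseteq V^\circ$. The pair is
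\emph{complete} if $\cone V=H^\circ$. A \emph{witness} is an element
$(w,u)\in H^\circ\times V^\circ$ with $\ip{u}{w}<0$. A pair is incomplete
exactly if it has a witness. The \emph{defect} of the pair is the minimum size
of a set $W$ with $H^\circ=\cone(V\cup W)$.

A vector $v\in\cone V$ is \emph{safe} if some witness $(w,u)$ has
$\ip{u}{v}=0$. A vector $a\in\cone H$ is \emph{safe} if some witness $(w,u)$
has $\ip{a}{w}=0$. The \emph{slack graph} is the bipartite graph whose nodes
are the generators and the normals, with an edge between $r$ and $b$ if
$\ip{b}{r}>0$. Except for the defect, all these notions are symmetric in $V$
and $H$.

\begin{lemma}\label{lem:decomp}
Let $(w,u)$ be a witness. If $z$ and $w+z$ lie in $\cone V$, then $w+z$ is a
nonnegative combination of $z$ and of safe generators. If $z$ and $u+z$ lie in
$\cone H$, then $u+z$ is a nonnegative combination of $z$ and of safe normals.
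\end{lemma}

\begin{proof}
By symmetry, it suffices to prove the first claim. Since $w\notin\cone V$,
there is a smallest $\sigma\in(0,1]$ with $w+\sigma z\in\cone V$. One of the
finitely many inequalities that define $\cone V$ is tight at this point and
violated at $w$. That is, some $u'\in V^\circ$ has $\ip{u'}{w+\sigma z}=0$ and
$\ip{u'}{w}<0$. Every generator that is used in a nonnegative representation
of $w+\sigma z$ is orthogonal to $u'$, and hence safe. Now add $(1-\sigma)z$.
\end{proof}

The next lemma provides the base case of our algorithm.

\begin{lemma}\label{lem:base}
There is a polynomial-time test for rational pairs that either returns a
witness or fails. It returns a witness for every incomplete pair in which no
two safe nodes are adjacent.
\end{lemma}

\begin{proof}
For each vector $u$ in a basis of $V^\perp$, and for its negative, we check by
linear programming whether $u\in\cone H$. If not, we obtain $w\in H^\circ$
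with $\ip{u}{w}<0$, and $(w,u)$ is a witness. We do the same with $V$ and $H$
exchanged.

Suppose that the test fails on an incomplete pair. Then
$V^\perp\subseteq\cone H$ and $H^\perp\subseteq\cone V$. Hence, $\cone V$ and
$H^\circ$ have the same linear span and the same lineality space $H^\perp$. We
pass to the quotient of the span by $H^\perp$. There, both cones are pointed
and full-dimensional. Since they differ, the dimension is at least~$2$. Choose
a facet normal $u$ of the smaller cone and an extreme ray $w$ of the larger
cone with $\ip{u}{w}<0$. They lift to a witness in $\R^d$. The generators in
$u^\perp$ are safe, and they span $u^\perp\ne\{0\}$. As $w\notin u^\perp$, one
of them, say $r$, is not a multiple of $w$. The normals orthogonal to $w$ are
safe, and their common kernel is the line through $w$. So one of them is
adjacent to $r$.
\end{proof}

To \emph{contract} a set $F\subseteq V$ means to replace $(V,H)$ by
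$(V\cup -F,\,H\cap F^\perp)$. To contract a set $G\subseteq H$ means to
replace $(V,H)$ by $(V\cap G^\perp,\,H\cup -G)$. The result is again a pair.
Geometrically, the first operation passes to a quotient, and the second one
passes to a face. In the slack graph, a contraction deletes the neighbors of
the contracted set and adds only isolated nodes.

\begin{lemma}\label{lem:contract}
A contraction does not increase the defect, and every unsafe node that
survives it remains unsafe. If the sum of the contracted set is safe, then the
new pair is incomplete.
\end{lemma}

\begin{proof}
Consider the contraction of $F\subseteq V$, and let $f$ be the sum of $F$. We
have $(V\cup -F)^\circ=V^\circ\cap F^\perp=V^\circ\cap f^\perp$. If
$x\in(H\cap F^\perp)^\circ$, then $x+tf\in H^\circ$ for large $t$, because
every deleted normal is positive on $f$. Thus, a witness $(w,u)$ of the new
pair gives a witness $(w+tf,u)$ of the old pair, with the same scalar products
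on all surviving nodes. This shows that unsafe nodes remain unsafe.
Conversely, an old witness with $\ip{u}{f}=0$ is also a new witness. Both
arguments apply to $G\subseteq H$ by symmetry.

Now let $H^\circ=\cone(V\cup W)$. The statement about $x+tf$ gives
$(H\cap F^\perp)^\circ=\cone(V\cup -F\cup W)$. The cone
$(H\cup -G)^\circ=H^\circ\cap G^\perp$ is a face of $H^\circ$, so it is
generated by $(V\cup W)\cap G^\perp$. In both cases, the new defect is at most
$|W|$.
\end{proof}

\subsection{An Extremal Witness}\label{sec:extremal}

Throughout this subsection, $(V,H)$ is incomplete, and
$v_1,\dots,v_k\in\cone V$ and $a_1,\dots,a_q\in\cone H$ are \emph{unsafe}
vectors. For $x\in H^\circ$ and $y\in V^\circ$, consider the geometric means
\[
  \alpha(x)=\prod_{j=1}^q\ip{a_j}{x}^{1/q}
  \qquad\text{and}\qquad
  \gamma(y)=\prod_{i=1}^k\ip{y}{v_i}^{1/k}.
\]

\begin{lemma}\label{lem:extremal}
We can multiply the $v_i$ and the $a_j$ by positive scalars such that the
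following holds. There is a witness $(w,u)$ with $\ip{u}{w}=-1$ and
$\ip{u}{v_i}=\ip{a_j}{w}=1$ for all $i$ and $j$, and
\begin{equation}\label{eq:extremal}
  \ip{y}{x}\ge-\gamma(y)\,\alpha(x)
  \qquad\text{for all $x\in H^\circ$ and $y\in V^\circ$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be finite generating sets of $H^\circ$ and $V^\circ$. The set
$X\times Y$ contains a witness. Since the $v_i$ and the $a_j$ are unsafe,
every witness $(x,y)$ has $\gamma(y)\alpha(x)>0$. Among the witnesses in
$X\times Y$, let $(w,u)$ maximize the ratio
$-\ip{y}{x}/(\gamma(y)\alpha(x))$, and let $\tau>0$ be the maximum. Then
$\ip{y}{x}\ge-\tau\gamma(y)\alpha(x)$ holds on all of $X\times Y$. The
geometric mean is homogeneous and superadditive, so this inequality extends to
$H^\circ\times V^\circ$.

Scale $u$ such that $\ip{u}{w}=-1$, and then scale each $v_i$ and each $a_j$
as required. This multiplies all ratios by the same constant. Hence, $(w,u)$
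still has the maximum ratio, which is now~$1$.
\end{proof}

Fix this scaling and this witness, and put
\[
  \bar v=\frac1k\sum_{i=1}^k v_i,\qquad
  \bar a=\frac1q\sum_{j=1}^q a_j,\qquad
  w_1=w+\frac{\bar v}{4},\qquad
  u_1=u+\frac{\bar a}{4}.
\]
We have $w_1\in H^\circ$ and $u_1\in V^\circ$. The next lemma says that we can
push $w_1$ into $\cone V$ along any single $v_i$, and that we can push $u_1$
into $\cone H$ along a small sample of the $a_j$. The first step is
exponentially long in $k$, but the second one has constant length.

\begin{lemma}\label{lem:push}
\textup{(1)} We have $w_1+4^kv_i\in\cone V$ for every $i$.

\textup{(2)} Let $\ell\ge1$ be an integer such that the defect is at most
$2^{\ell-1}$. Let $c$ be $32$ times the average of $64\ell$ independent
uniform samples from $a_1,\dots,a_q$. Then $u_1+c\in\cone H$ with probability
at least $1/2$.
\end{lemma}

\begin{proof}
For (1), put $t_i=4^{k-1}$, and $t_h=1/4$ for $h\ne i$. These numbers have
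product~$1$. For $y\in V^\circ$, the inequality of arithmetic and geometric
means and \eqref{eq:extremal} give
\[
  \ip{y}{\bar v/4+4^kv_i}\ \ge\ \frac1k\sum_{h=1}^k t_h\ip{y}{v_h}
  \ \ge\ \gamma(y)\ \ge\ -\ip{y}{w}.
\]
Thus, $w_1+4^kv_i\in(V^\circ)^\circ=\cone V$.

For (2), write $H^\circ=\cone(V\cup W)$ with $|W|\le 2^{\ell-1}$. We need
$\ip{u_1+c}{x}\ge0$ for all $x\in V\cup W$. This is clear unless $x\in W$ and
$\ip{u_1}{x}<0$. In that case, $(x,u)$ is a witness, and we scale $x$ such
that $\alpha(x)=1$. By \eqref{eq:extremal}, we have $\ip{u}{x}\ge-1$. It
follows that $\ip{u_1}{x}\ge-1$ and $\ip{\bar a}{x}<4$.

Let $f>0$ be the fraction of indices $j$ with $\ip{a_j}{x}\ge 1/2$. The
average of $\ip{a_j}{x}$ over these indices is at most $4/f$, so
$1=\alpha(x)\le(1/2)^{1-f}(4/f)^f$. In other words, $f\log(8/f)\ge 1$. The
left side increases on $(0,1]$, and it equals $3/4$ at $f=1/8$. Hence,
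$f>1/8$. By Chernoff's bound, at least $4\ell$ of the $64\ell$ samples have
$\ip{a_j}{x}\ge1/2$, except with probability $e^{-\ell}$. If so, then
$\ip{c}{x}\ge 1$, as needed. A union bound over $W$ finishes the proof.
\end{proof}

\subsection{Useful Sets in Bipartite Graphs}

Fix $\eps>0$ such that $1/\eps$ is an integer, and put $\theta=\eps/32$. Let
$\Gamma$ be a bipartite graph with at least one edge, and let $A$ and $B$ be
its sides, in either order. Let $D_B$ be the largest power of two that does
not exceed the maximum degree in $B$. The \emph{top nodes} of $B$ are those of
degree at least $D_B$, and the \emph{top edges} of $B$ are the edges incident
to them. If there are $t$ top nodes and $e$ top edges, then
$D_Bt\le e<2D_Bt$.

A set $F\subseteq A$ is \emph{useful} if it is adjacent to at least
$\theta t$ top nodes of $B$. Deleting the neighbors of a useful set removes at
least $\theta e/2$ top edges of $B$. A node $z$ is \emph{heavy} if $\{z\}$ is
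useful.

\begin{lemma}\label{lem:pack}
Suppose that no node of $A$ is heavy, and that $X\subseteq A$ is incident to
at least $3/4$ of the top edges of $B$. In polynomial time, we can find a
nonempty family of pairwise disjoint useful subsets of $X$, without isolated
nodes, such that each node of $B$ is adjacent to at most an $\eps$-fraction of
the sets.
\end{lemma}

\begin{proof}
We construct $2D_B/\eps=D_B/(16\theta)$ disjoint useful sets. This suffices,
because each node of $B$ has fewer than $2D_B$ neighbors. The sets are built
one after the other. While the current set $F$ is not useful, we add to it an
unused node of $X$ for which more than half of its top neighbors are not yet
adjacent to $F$.

We must check that such a node exists. No node of $A$ is heavy, so each set is
adjacent to at most $2\theta t$ top nodes. By our rule, it is then incident to
at most $4\theta t$ top edges. Thus, the used nodes never account for more
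than $D_Bt/4\le e/4$ top edges, and the unused nodes of $X$ account for at
least $e/2$. While $F$ is not useful, fewer than $2D_B\theta t\le e/16$ edges
end in top nodes that are adjacent to $F$. The desired node exists by
averaging.
\end{proof}

\section{A Branching Algorithm}\label{sec:algorithm}

We first solve the following problem. We are given a rational pair
$(V_0,H_0)$ and integers $m,\Delta\ge2$ with $|H_0|\le m$ and
$|V_0|\le\Delta$. If the pair is incomplete and has defect at most $\Delta$,
we must find a witness. In Section~\ref{sec:final}, we use the solution to
enumerate vertices. Our parameters are
\[
  \lambda=\big\lceil\log^{1/3}(2m)\big\rceil,\quad
  k=200\lambda^2,\quad
  M=4^k,\quad
  \ell=\lceil\log(m+\Delta)\rceil+3,\quad
  \eps=M^{-5}\ell^{-2}.
\]
We will twice use the following estimate. Among $k$ independent events of
probability at most $2^{-k}$ each, more than $\lambda$ occur with probability
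at most
\begin{equation}\label{eq:rare}
  2^k\cdot 2^{-k(\lambda+1)}=2^{-200\lambda^3}\le\frac1{16m}.
\end{equation}

\subsection{Description of the Algorithm}

The procedure $\Search(V,H,S)$ receives a pair and a set $S$ of \emph{marked}
nodes. A mark records the guess that the node is unsafe. The first call is
$\Search(V_0,H_0,\emptyset)$, and the parameters remain fixed during the
recursion. Let $\Gamma$ be the subgraph of the slack graph that is induced by
the unmarked nodes. There are three cases.

\medskip\noindent\textbf{Case 1:} $\Gamma$ has no edges. Run the test of
Lemma~\ref{lem:base} on $(V,H)$.

\medskip\noindent\textbf{Case 2:} $\Gamma$ has a heavy node $z$, on either
side. Make two recursive calls: one after contracting $\{z\}$, and one after
marking $z$.

\medskip\noindent\textbf{Case 3:} $\Gamma$ has edges, but no heavy node. Apply
Lemma~\ref{lem:pack} to the set of all generators in $\Gamma$. In the
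resulting family, find by exhaustive search sets $F_1,\dots,F_k$, not
necessarily distinct, such that
\begin{itemize}
\item[(a)] each normal in $\Gamma$ is adjacent to $F_i$ for at most $\lambda$
  indices $i$; and
\item[(b)] the set $X$ of normals in $\Gamma$ that are adjacent to no $F_i$ is
  incident to at least $3/4$ of the top edges of the generator side.
\end{itemize}
Apply Lemma~\ref{lem:pack} to $X$, and let $G_1,\dots,G_q$ be the result. For
each of the sets $F_1,\dots,F_k,G_1,\dots,G_q$, make one recursive call after
contracting this set.

\medskip
The sets $F_i$ exist. Indeed, if we choose them independently and uniformly
from the family, then (a) fails with probability at most $1/8$ by
\eqref{eq:rare}, and (b) fails with probability at most $4k\eps$ by Markov's
inequality.

We contract only non-isolated nodes. Hence, every pair in the recursion has
the form
\[
  \big((V_0\cap G^\perp)\cup -F,\ (H_0\cap F^\perp)\cup -G\big)
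\]
for mutually orthogonal sets $F\subseteq V_0$ and $G\subseteq H_0$. In
particular, it has at most $2\Delta$ generators and at most $2m$ normals.
Suppose that Case~1 finds a witness $(w,u)$ for such a pair, and let $f$ and
$g$ be the sums of $F$ and $G$. For large $t$, we have $w+tf\in H_0^\circ$ and
$u+tg\in V_0^\circ$, and the scalar product of these two vectors is
$\ip{u}{w}$. We return this witness for $(V_0,H_0)$ and stop. If no call finds
a witness, the algorithm \emph{fails}.

\subsection{Running Time}

We write
\[
  \Phi(m,\Delta)=\exp\Big(2^{O(\log^{2/3}m)}\log^5\Delta\Big),
\]
where the hidden constant is absolute.

\begin{lemma}\label{lem:time}
On a pair of bit length $L$, the algorithm takes $\Phi(m,\Delta)\poly(L)$
time.
\end{lemma}

\begin{proof}
Consider a path in the recursion tree. Each step deletes a non-isolated node
from $\Gamma$, and no step creates an edge. Thus, the path has length at most
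$m+\Delta$.

Next, we count the contractions on the path. For a side $B$, the number $D_B$
never increases, and it takes at most $\ell$ values. While it stays the same,
the set of top edges of $B$ can only shrink. Every contraction of a set from
the other side removes at least a $\theta/2$-fraction of these edges, because
we contract only useful sets. There are at most $m\Delta$ edges, so this
happens $O(\ell/\eps)$ times for each value of $D_B$. Hence, the path has
$O(\ell^2/\eps)$ contractions.

A call has at most one child that is obtained by marking, and at most $k+m$
other children. So a path is determined by its length and by the positions and
choices of its contractions. It follows that the tree has
$2^{O(\ell^3/\eps)}$ nodes. Each node takes $\Delta^{O(k)}\poly(L)$ time.
Finally, $\ell^3/\eps=2^{10k}\ell^5=2^{O(\log^{2/3}m)}\log^5\Delta$.
\end{proof}

\subsection{Correctness}\label{sec:correct}

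The only difficulty is to show that in Case~3, some contraction keeps the pair
incomplete. This is the content of the following lemma.

\begin{lemma}\label{lem:key}
Let $(V,H)$ be an incomplete pair with $|V|\le2\Delta$, $|H|\le 2m$, and
defect at most $\Delta$. Let $v_1,\dots,v_k\in\cone V$ and
$a_1,\dots,a_q\in\cone H$, $q\ge1$, be vectors such that
\begin{itemize}
\item[\textup{(A)}] $\ip{a_j}{v_i}=0$ for all $i$ and $j$;
\item[\textup{(B)}] each safe normal is positive on $v_i$ for at most
  $\lambda$ indices $i$; and
\item[\textup{(C)}] each safe generator is positive on $a_j$ for at most
  $\eps q$ indices $j$.
\end{itemize}
Then one of the vectors $v_1,\dots,v_k,a_1,\dots,a_q$ is safe.
\end{lemma}

\begin{proof}
Suppose that all of them are unsafe. We scale them as in
Lemma~\ref{lem:extremal}, which preserves the hypotheses, and we use the
notation of Section~\ref{sec:extremal}. By (A), we have
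\[
  \ip{u_1}{w_1}=-1/2,\qquad \ip{u_1}{v_i}=1,\qquad \ip{\bar a}{w_1}=1.
\]
We will construct random vectors $x$ and $y$ that violate \eqref{eq:extremal}
with positive probability. Put
\[
  \kappa=\frac1{kM}\qquad\text{and}\qquad T=k^3M^2\ell .
\]

\medskip\noindent\textbf{Cutting into Pieces.}
Let $\mathcal D$ be the distribution of the vector $c$ from
Lemma~\ref{lem:push}(2), conditioned on $u_1+c\in\cone H$. Every $c$ in its
finite support has $\ip{c}{w_1}=32$ and is orthogonal to all $v_i$. By (C),
the probability that $c\sim\mathcal D$ is positive on a given safe generator
is at most $2\cdot 64\ell\eps$.

For each such $c$, we apply Lemma~\ref{lem:decomp} with $z=\bar a/4+c$. It
writes $u_1+c$ as a sum of \emph{terms} in $\cone H$, each of which is a
multiple of $z$ or of a safe normal. We fix this representation. By (A) and
(B), each term is positive on $v_i$ for at most $\lambda$ indices $i$. Let
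$\eta_i(c)$ be the sum of the terms that are positive on $v_i$. Then
$u_1+c-\eta_i(c)$ is orthogonal to $v_i$, and
\begin{equation}\label{eq:pieces}
  \eta_i(c),\qquad u_1+c-\eta_i(c),\qquad
  \lambda(u_1+c)-\sum_{h=1}^k\eta_h(c)
  \qquad\text{all lie in $\cone H$.}
\end{equation}
Similarly, Lemmas~\ref{lem:push}(1) and~\ref{lem:decomp} write $w_1+Mv_i$ as a
sum of terms in $\cone V$, each of which is a multiple of $\bar v/4+Mv_i$ or
of a safe generator. We fix such a representation for each $i$.

Now draw independent vectors $c_{it}\sim\mathcal D$, for $i=1,\dots,k$ and
$t=1,\dots,T$, and put
\[
  c_i=\frac1T\sum_{t=1}^T c_{it}\qquad\text{and}\qquad
  \eta_i=\frac1T\sum_{t=1}^T\eta_i(c_{it}).
\]
Let $\xi_i$ be the sum of those terms of $w_1+Mv_i$ on which $c_i$ is
positive. The vectors $\xi_1,\dots,\xi_k$ are independent random variables. A
fixed term belongs to $\xi_i$ with probability at most
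\begin{equation}\label{eq:term}
  128\,\ell\,\eps\, T=128\,k^3M^{-3}\le M^{-2}.
\end{equation}

\medskip\noindent\textbf{Matching Pieces Have a Large Product.}
The vector $Y=u_1+c_i-\eta_i$ lies in $\cone H$ and is orthogonal to $v_i$.
The vector $X=w_1+Mv_i-\xi_i$ lies in $\cone V$ and is orthogonal to $c_i$.
Since also $\ip{c_i}{v_i}=0$, we get
\[
  0\le\ip{Y}{X}=\ip{Y-c_i}{X-Mv_i}=\ip{u_1-\eta_i}{w_1-\xi_i}.
\]
Both $\ip{u_1}{\xi_i}$ and $\ip{\eta_i}{w_1}$ are nonnegative. Hence, for
every outcome of the experiment,
\begin{equation}\label{eq:cell}
  \ip{\eta_i}{\xi_i}\ge-\ip{u_1}{w_1}=1/2.
\end{equation}
We want to collect these $k$ products with a negative sign, while using only
$\lambda+1$ copies of $w_1$. Define
\[
  x=(\lambda+1)\,w_1+\sum_{i=1}^k\big(Mv_i-\xi_i\big)
  \qquad\text{and}\qquad
  y=\kappa\,u_1+\lambda\,\E[c]+\sum_{i=1}^k\big(\eta_i-\E[\eta_i]\big).
\]

\medskip\noindent\textbf{The Vector $x$.}
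Fix $b\in H$, and put $g_i=\ip{b}{\xi_i}/\ip{b}{w_1+Mv_i}$, where $0/0=0$. The
$g_i$ are independent, they lie in $[0,1]$, and $\E[g_i]\le M^{-2}$ by
\eqref{eq:term}. By Markov's inequality,
$\Pr[g_i>1/k]\le kM^{-2}\le 2^{-k}$. Thus, \eqref{eq:rare} shows that
$\sum_i g_i\le\lambda+1$, except with probability $1/(16m)$. If so, then
\[
  \ip{b}{x}=\Big(\lambda+1-\sum_{i=1}^k g_i\Big)\ip{b}{w_1}
            +M\sum_{i=1}^k(1-g_i)\ip{b}{v_i}\ \ge\ 0.
\]
Hence, $x\in H^\circ$ with probability at least $7/8$. Furthermore, $u_1$ is
nonnegative on all terms of $w_1+Mv_i$, and $\ip{u_1}{w_1+Mv_i}\le M$. So
\eqref{eq:term} gives $\E\big[\sum_i\ip{u_1}{\xi_i}\big]\le k/M\le
1/(8\lambda)$. By Markov's inequality again, we have with probability at least
$3/4$ that
\begin{equation}\label{eq:x}
  x\in H^\circ\qquad\text{and}\qquad
  \sum_{i=1}^k\ip{u_1}{\xi_i}\le\frac1\lambda .
\end{equation}

\medskip\noindent\textbf{The Vector $y$.}
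We use Hoeffding's inequality~\cite{Hoeffding} in the following form. If
$f_1,\dots,f_k$ are functions of $c$ with values in $[0,\omega]$, then
\[
  Z=\sum_{i=1}^k\Big(\frac1T\sum_{t=1}^T f_i(c_{it})-\E[f_i(c)]\Big)
\]
exceeds $\kappa\omega$ with probability at most
$\exp(-2\kappa^2T/k)=e^{-2\ell}$. The same holds for $-Z$.

Fix $r\in V$, and let $\omega=\ip{u_1}{r}\ge0$. Put
\[
  f_i(c)=\ip{\eta_i(c)}{r}\cdot\frac{\omega}{\omega+\ip{c}{r}},
\]
again with $0/0=0$. By \eqref{eq:pieces}, we have
$0\le\ip{\eta_i(c)}{r}\le\omega+\ip{c}{r}$ and
$\sum_i\ip{\eta_i(c)}{r}\le\lambda(\omega+\ip{c}{r})$. It follows that
$f_i(c)\in[0,\omega]$, that $f_i(c)\le\ip{\eta_i(c)}{r}$, and that
\[
  \sum_{i=1}^k\ip{\eta_i(c)}{r}\le\sum_{i=1}^k f_i(c)+\lambda\ip{c}{r}.
\]
We use the second fact for the sampled part of $y$, and the third one for the
expectations. This gives $\ip{y}{r}\ge\kappa\omega+Z$, which is nonnegative
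except with probability $e^{-2\ell}$.

We apply Hoeffding's inequality two more times. By \eqref{eq:pieces}, the
functions $f_i(c)=\ip{\eta_i(c)}{\bar v}$ take values in $[0,1]$, and for them
$\ip{y}{\bar v}=\kappa+Z$. The functions $f_i(c)=\ip{\eta_i(c)}{w_1}$ take
values in $[0,32]$, and for them $\ip{y}{w_1}\le32\lambda+Z$. The total
failure probability is at most $(2\Delta+2)e^{-2\ell}\le1/4$. Thus, we have
with probability at least $3/4$ that
\begin{equation}\label{eq:y}
  y\in V^\circ,\qquad \ip{y}{\bar v}\le2\kappa,\qquad\text{and}\qquad
  \ip{y}{w_1}\le33\lambda .
\end{equation}

\medskip\noindent\textbf{The Contradiction.}
Fix an outcome that satisfies \eqref{eq:x} and \eqref{eq:y}. By
\eqref{eq:pieces}, the vector
\[
  y-\eta_i+\lambda u_1=\kappa u_1+\sum_{h\ne i}\eta_h
     +\E\Big[\lambda(u_1+c)-\sum_{h=1}^k\eta_h(c)\Big]
\]
lies in $V^\circ$. With \eqref{eq:cell}, this yields
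$\ip{y}{\xi_i}\ge1/2-\lambda\ip{u_1}{\xi_i}$, and hence
$\sum_i\ip{y}{\xi_i}\ge k/2-1$. Therefore,
\[
  \ip{y}{x}=(\lambda+1)\ip{y}{w_1}+kM\ip{y}{\bar v}-\sum_{i=1}^k\ip{y}{\xi_i}
  \ \le\ 66\lambda^2+2-100\lambda^2+1\ \le\ -31 .
\]
On the other hand, $\ip{\bar a}{x}\le\lambda+1$. So \eqref{eq:extremal} and
the inequality of arithmetic and geometric means give
\[
  \ip{y}{x}\ \ge\ -\ip{y}{\bar v}\,\ip{\bar a}{x}
  \ \ge\ -2\kappa(\lambda+1)\ \ge\ -1 ,
\]
a contradiction.
\end{proof}

\begin{theorem}\label{thm:search}
Let $m,\Delta\ge2$, and let $(V_0,H_0)$ be a rational pair of bit length $L$
with $|H_0|\le m$ and $|V_0|\le\Delta$. In $\Phi(m,\Delta)\poly(L)$ time,
$\Search$ either returns a witness or fails. If the pair is incomplete and has
defect at most $\Delta$, then $\Search$ returns a witness.
\end{theorem}

\begin{proof}
Only the last claim remains to be shown. By Lemma~\ref{lem:contract}, all
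pairs in the recursion have defect at most $\Delta$. We say that a call is
\emph{good} if its pair is incomplete and all its marked nodes are unsafe. The
first call is good. In a good call, $\Gamma$ contains every safe node. Thus, a
good call in Case~1 finds a witness, by Lemma~\ref{lem:base}. It suffices to
show that every other good call has a good child.

In Case~2, we contract $z$ if it is safe, and we mark it otherwise. The
resulting call is good by Lemma~\ref{lem:contract}. In Case~3, let $v_i$ be
the sum of $F_i$, and let $a_j$ be the sum of $G_j$. Condition (A) holds
because $G_j\subseteq X$. Condition (B) follows from (a), and condition (C)
follows from Lemma~\ref{lem:pack}. By Lemma~\ref{lem:key}, one of the sets has
a safe sum. By Lemma~\ref{lem:contract}, its contraction gives a good call.
\end{proof}

\subsection{The Final Algorithm}\label{sec:final}

We can now enumerate vertices. For a polyhedron $Q$ with at least one vertex,
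let $\Delta_Q\ge2$ be the smallest integer such that every vertex lies on at
most $\Delta_Q$ edges, bounded or unbounded.

\begin{theorem}\label{thm:main}
Let $Q$ be a polyhedron with $n\ge1$ vertices, given by $m\ge2$ rational
inequalities of total bit length $L$. There are deterministic algorithms with
the following properties.
\begin{itemize}
\item[\textup{(1)}] The first algorithm is also given an integer
  $\Delta\ge2$. It prints distinct vertices of $Q$ with delay
  $\Phi(m,\Delta)\poly(L)$, and it stops within the same time after the last
  one. If $\Delta\ge\Delta_Q$, it prints all vertices.
\item[\textup{(2)}] The second algorithm is given only the inequalities. It
  prints only vertices of $Q$, each one once, and it has printed all of them
  after $n\cdot\Phi(m,\Delta_Q)\poly(L)$ steps.
\end{itemize}
If $Q$ is a polytope and $N=m+n$, then the bound in \textup{(2)} is
$\exp\big(2^{O(\log^{2/3}N)}\big)\poly(L)$.
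\end{theorem}

\begin{proof}
We first explain how to find the edges at a vertex $p$. Let $H$ be the set of
inner normals of the inequalities that are tight at $p$. The cone $H^\circ$ is
pointed, and its extreme rays are the edge directions at $p$. We represent
them by the vertices of the polytope
$R=\{x\in H^\circ\mid\sum_{b\in H}\ip{b}{x}=1\}$. Starting with
$V=\emptyset$, we repeatedly run $\Search$ on $(V,H)$. If it returns a witness
$(w,u)$, we compute a vertex $x$ of $R$ that minimizes $\ip{u}{x}$. The
minimum is negative, so $x\notin V$, and we add $x$ to $V$. We stop when
$\Search$ fails or when $|V|=\Delta$.

The vertices of $R$ have bit length $\poly(L)$, so this takes
$\Phi(m,\Delta)\poly(L)$ time. If $\Delta\ge\Delta_Q$, then every pair $(V,H)$
has defect at most $\Delta$, and Theorem~\ref{thm:search} shows that we find
all edge directions.

For (1), we compute one vertex by linear programming, and we run breadth-first
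search from it. When a vertex leaves the queue, we print it, we compute its
edge directions as above, and we follow each of them to the next vertex, if
there is one. The vertices and bounded edges of $Q$ form a connected graph, so
the claim follows.

For (2), we run the first algorithm with $\Delta=2,4,8,\dots$, and we suppress
repeated output. Each run visits at most $n$ vertices, and the first run with
$\Delta\ge\Delta_Q$ visits all of them. Finally, a polytope has
$\Delta_Q\le N$.
\end{proof}

To compute the convex hull of $m$ points, we pass to their affine hull, move
their centroid to the origin, and apply Theorem~\ref{thm:main} to the polar
polytope. Then $n$ is the number of facets, and $\Delta$ bounds the number of
ridges in a facet. For polytope verification, we obtain the following.

\begin{corollary}\label{cor:verify}
Let $P$ be a nonempty set of rational points and $\HsSet$ a set of rational
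halfspaces, of total bit length $L$, such that $\fh{\HsSet}$ is bounded and
contains $P$. Suppose that exactly $t\ge1$ vertices of $\fh{\HsSet}$ are
missing from $P$. Then we can find one of them in
$\Phi(|\HsSet|,|P|+t)\poly(L)$ time, without knowing $t$.
\end{corollary}

\begin{proof}
Let $V=\{(p,1)\mid p\in P\}$. Let $H$ consist of $(0,1)$ and of the vector
$(-a,\beta)$ for each halfspace $\ip{a}{x}\le\beta$ in $\HsSet$. Then $(V,H)$
is an incomplete pair of defect $t$. We run $\Search$ with
$\Delta=2|P|,4|P|,\dots$ until it returns a witness $(w,u)$. A vertex of
$\fh{\HsSet}$ that minimizes $\ip{u}{(x,1)}$ is missing from $P$.
\end{proof}

\begin{corollary}\label{cor:reduction}
Suppose that a polynomial-time reduction maps each Boolean formula of size $s$
to polytopes $\ch{P}\subseteq\fh{\HsSet}$ that are equal exactly if the
formula is unsatisfiable. Suppose also that the number of missing vertices is
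at most $2^{\log^{O(1)}s}$ times the number of satisfying assignments. Then
satisfiability can be decided in randomized time $2^{s^{o(1)}}$.
\end{corollary}

\begin{proof}
Valiant and Vazirani~\cite{VV} gave a randomized polynomial-time map that
keeps unsatisfiable formulas unsatisfiable, and that turns a satisfiable
formula into one with exactly one satisfying assignment with probability
$\Omega(1/s)$. We apply this map and then the reduction. We run the algorithm
of Corollary~\ref{cor:verify} for the time that it needs if there is exactly
one satisfying assignment, and we accept if it finds a missing vertex. We
repeat this $O(s)$ times.
\end{proof}

\noindent\textbf{Remark.}
We have not optimized the constants, and they are far too large for practical
use. Two questions remain open. First, the bound on the defect is used only in
Lemma~\ref{lem:push}(2). A proof of Lemma~\ref{lem:key} without this
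hypothesis would give a stopping rule for Theorem~\ref{thm:main}(2), and it
would solve polytope verification in time $2^{N^{o(1)}}\poly(L)$. Second, the
factor $2^{O(\log^{2/3}m)}$ in the exponent comes from the step length $4^k$
in Lemma~\ref{lem:push}(1). We do not know whether all vertices can be found
in quasi-polynomial time.

\end{document}
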